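# A positive basis for minuscule plane partitions permuted by a Coxeter element

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every minuscule weight λ of a simply laced Lie algebra and every m, we construct a basis of V(mλ), indexed by plane partitions of height m, on which a Coxeter element acts by piecewise-linear toggles. Such bases were known only for rectangles and for m ≤ 2. The construction is uniform, and the bases multiply with nonnegative integer structure constants. It extends Stembridge's explanation of the q = −1 phenomenon to all roots of unity of order dividing the Coxeter number. We also prove the cyclic sieving conjecture for staircase plane partitions in all heights.

## 1. Introduction

At q = −1, MacMahon's generating function for plane partitions in a box counts the self-complementary ones. Stembridge [St1] explained this for all minuscule posets. The plane partitions index a basis of a representation, a group element permutes the basis by complementation, and its trace can be computed in two ways. Our starting point is Eisenkölbl's remark [E] that most related evaluations lack an explanation of this kind. We supply one for the extension of Stembridge's theorem to higher roots of unity.

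### Notation

Let G be a simply connected, simply laced simple complex group. Write 𝔤 for its Lie algebra, α_i (i ∈ I) for the simple roots, W for the Weyl group and h for the Coxeter number. Roots satisfy (α,α) = 2. Let n_i = exp(e_i)exp(−f_i)exp(e_i) be the Tits lift of s_i, and put $\mathbf e(x)=e^{2\pi\sqrt{-1}\,x}$.

Fix a minuscule fundamental weight λ = ω_o. Let P be its minuscule poset, whose elements are labelled by I. Every minuscule poset arises this way. Let PP_m be the set of order-reversing maps π: P → {0,…,m}, and put

$$d(\pi)=\sum_{p\in P}\pi(p)\,\alpha_{\mathrm{label}(p)},\qquad F_m(q)=\sum_{\pi\in PP_m}q^{\sum_p\pi(p)}.$$

The *toggle* at p replaces π(p) by

$$\min_{p'\lessdot p}\pi(p')+\max_{p'\gtrdot p}\pi(p')-\pi(p),$$

where an empty minimum is m and an empty maximum is 0. Let τ_i be the product of the toggles with label i. For a Coxeter element $c=s_{i_r}\cdots s_{i_1}$, put $\gamma_c=\tau_{i_r}\cdots\tau_{i_1}$. *Rowmotion* toggles all elements from top to bottom. It is conjugate to every γ_c [RS, O].

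### Previous results

Hopkins [H] conjectured that $\gamma_c^k$ has $F_m(\mathbf e(k/h))$ fixed points. A basis of V(mλ) explaining this was known in three cases:

- rectangles with the long cycle, for all m (Rhoades [Rh]);
- all P, for m = 1 (Rush and Shi [RS]);
- all P, for m = 2 (Rush [Ru], September 2026).

Rush reports that the numerical identity has been confirmed in general by GPT 5.6 Sol under his guidance, but without a representation-theoretic explanation. He poses the construction of compatible bases for arbitrary m as an open problem. Even the identity $\gamma_c^h=1$ was known for general m only case by case [GR, O], since the uniform argument in [GPT] has a gap identified in [Ru].

For staircases, which are not minuscule, the analogous conjecture [H, PPSS] was known for m = 1 [AST] and m = 2 [HKP].

### New results

Let $A=\bigoplus_{m\ge0}V(m\lambda)$ with the Cartan product. This is the homogeneous coordinate ring of a minuscule flag variety. For an orientation Q of the Dynkin diagram, s_iQ is obtained by reversing the arrows at i.

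**Theorem A.** *For each orientation Q there are bases $\{b^Q_\pi:\pi\in PP_m\}$ of V(mλ), for all m ≥ 0, with $b_\pi^Q$ of weight mλ − d(π), such that:*

1. *The structure constants of A in this basis are nonnegative integers.*
2. *If i is a sink or source of Q, then $n_i\,b^Q_\pi=\pm\, b^{s_iQ}_{\tau_i\pi}$.*
3. *Let $c=s_{i_r}\cdots s_{i_1}$, and let Q orient each edge from $i_k$ to $i_j$ when k > j. Then c has a representative g ∈ G such that, for all m and all π ∈ PP_m,*
$$\mathbf e\big(m(\lambda,\lambda)/2\big)\;g\,b^Q_\pi=b^Q_{\gamma_c\pi}.$$

**Theorem B.** *On PP_m we have $\gamma_c^h=1$, and $\gamma_c^k$ has exactly $F_m(\mathbf e(k/h))$ fixed points. If τ₊ and τ₋ are the products of the τ_i over the two colour classes of the Dynkin diagram, then the alternating product ⋯τ₋τ₊ with h factors is complementation.*

Theorem A solves Rush's problem. In Theorem B the novelty is the proof, which uses no classification. For even h, the self-complementary plane partitions are the fixed points of $(\tau_-\tau_+)^{h/2}$, so Stembridge's theorem is the case k = h/2.

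**Theorem C.** *Let n ≥ 2 and m ≥ 1. On plane partitions of staircase shape (n−1,…,1) and height m, the d-th power of rowmotion has $\mathrm{Cat}(\mathbf e(d/2n))$ fixed points, where*
$$\mathrm{Cat}(q)=\prod_{1\le i\le j\le n-1}\frac{1-q^{2m+i+j}}{1-q^{i+j}}.$$

These staircase plane partitions encode the transpose-complementary plane partitions in an n × n × 2m box. The proof of Theorem C, in Section 7, is independent of the rest.

### Method

The basis vectors are top-dimensional components of varieties of representations of Q over ℂ[t]/(t^m). We multiply them by letting eigenvalues of t collide. This is modelled on the Beilinson–Drinfeld fusion of Mirković–Vilonen cycles (see [BKK]). The link between Jordan types, reflection functors and toggles is due to Garver, Patrias and Thomas [GPT]. For m = 2 our basis is dual, up to scalars, to Rush's.

## 2. Minuscule posets

Put Ω = Wλ, and identify d ∈ ℤ^I with Σ d_iα_i. The Euler form of Q is

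$$\langle d,e\rangle=\sum_i d_ie_i-\sum_{i\to j}d_ie_j .$$

It satisfies ⟨d,e⟩ + ⟨e,d⟩ = (d,e).

We use the following standard properties of P [P, St2]. Elements with equal or adjacent labels are comparable. Covering pairs have adjacent labels. The map $J\mapsto\lambda-\sum_{p\in J}\alpha_{\mathrm{label}(p)}$ is a bijection from order ideals to Ω.

For π ∈ PP_m, let π_i be the partition formed by the values of π on the elements labelled i. Let $d^k_i$ be the length of its k-th column. Then $\lambda-d^k$ is the weight of the ideal {π ≥ k}. So PP_m is in bijection with the sequences

$$d^1\ge d^2\ge\dots\ge d^m,\qquad \lambda-d^k\in\Omega. \tag{1}$$

We call the $\lambda-d^k$ the *level weights* of π. Complementation $\pi\mapsto\pi^*$ applies w₀ to the multiset of level weights.

**Lemma 1.** *For d ∈ ℤ^I we have ⟨d,d⟩ ≥ d_o, with equality exactly when λ − d ∈ Ω.*

*Proof.* We have |λ−d|² − |λ|² = 2(⟨d,d⟩ − d_o). A shortest vector μ in the coset of λ modulo the root lattice satisfies |(μ,α)| ≤ 1 for all roots α. The only dominant weight in this coset with that property is λ. Hence the shortest vectors are exactly the elements of Ω. ∎

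**Lemma 2.** *Fix π and i. Let p₁ < … < p_n be the elements labelled i, with values x₁ ≥ … ≥ x_n. List as y₁ ≥ y₂ ≥ … the values of π on elements whose labels are adjacent to i, together with one extra value m if i = o, and pad with zeros. Then y_j = 0 for j > 2n,*
$$y_{2r-1}\ge x_r\ge y_{2r},$$
*and τ_i replaces x_r by $y_{2r-1}+y_{2r}-x_r$.*

*Proof.* Call an element a neighbour if its label is adjacent to i. The weight μ of the ideal {p < p_r} satisfies (μ,α_i) = 1, because p_r can be added to that ideal. Therefore
$$\delta_{io}+\#\{\text{neighbours below }p_r\}=2r-1.$$
All other neighbours lie above p_r. So the minimum and maximum in the toggle at p_r are $y_{2r-1}$ and $y_{2r}$. Finally, (w₀λ,α_i) ≤ 0 shows that the unpadded list has at most 2n entries. ∎

Write σ ⊴ π if d(σ) = d(π) and every σ_i is dominated by π_i.

**Lemma 3.** *If two bijections f, f′ between the same finite sets of plane partitions satisfy f(π) ⊴ f′(π) for all π, then f = f′.*

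*Proof.* The sum of the squares of the entries is strictly increasing for ⊴, and its totals over the two images agree. ∎

## 3. A ring of components

All varieties carry their reduced structure.

### The varieties

For z ∈ ℂ^m put $\Lambda_z=\mathbb C[t]/\prod_k(t-z_k)$. This is a Frobenius algebra, with functional "coefficient of $t^{m-1}$". So for finite-dimensional modules M there are isomorphisms, valid in families,

$$\mathrm{Hom}_{\Lambda_z}(\Lambda_z,M)=M,\qquad \mathrm{Hom}_{\Lambda_z}(M,\Lambda_z)=M^*. \tag{2}$$

For d ∈ ℕ^I, let $\mathcal X=\mathcal X^Q(m,d)$ be the variety of triples (z,N,x), where

- z ∈ ℂ^m;
- for each i, the matrix N_i makes $X_i=\mathbb C^{d_i}$ a Λ_z-module;
- for each arrow a: i → j, the map x_a: X_i → X_j is Λ_z-linear.

The connected group $G_d=\prod GL(d_i)$ acts on 𝒳. Put $D=\dim G_d-d_o$. For π ∈ PP_m with d(π) = d, let C_π be the locus where z = 0 and each N_i has Jordan type π_i.

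**Lemma 4.** *Every fibre of 𝒳 → ℂ^m has dimension at most D. The components of dimension D of the fibre over 0 are the closures $\overline{C_\pi}$.*

*Proof.* Fix z and the isomorphism types of the X_i. This gives one of finitely many strata of the fibre. It is a vector bundle over a G_d-orbit, so it is irreducible of dimension
$$\dim G_d-\sum_i\dim\mathrm{End}(X_i)+\sum_{i\to j}\dim\mathrm{Hom}(X_i,X_j).$$
For nilpotent ℂ[t]-modules, dim Hom is the scalar product of the column lengths of the two Jordan types. The dimension is therefore $\dim G_d-\sum_k\langle d^k,d^k\rangle$, where the $d^k$ are the vectors of column lengths, taken over all eigenvalues. These vectors sum to d. Now apply Lemma 1 and (1). ∎

### Horizontal cycles

Let L ⊂ ℂ^m be a linear subspace. A *horizontal cycle over L* is an algebraic cycle of dimension D + dim L on $\mathcal X|_L$. By Lemma 4 this is the largest possible dimension, so rational equivalence between such cycles is equality. Their components are G_d-stable and dominate L. In particular, a horizontal cycle is determined by its part over any dense open subset of L.

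To restrict a horizontal cycle to a hyperplane in L, take the divisor of the hyperplane's equation on each component. The result is horizontal, and effective cycles stay effective. Iterating defines restriction to any subspace of L. This is the refined Gysin map, so it is independent of the intermediate subspaces and commutes with flat pullback [Fu, Theorems 6.2 and 6.5].

Let m = m′ + m″. Let $U\subset\mathbb C^{m'}\times\mathbb C^{m''}$ be the open set where no coordinate of the first block equals one of the second. By the Chinese remainder theorem,

$$\mathcal X(m,d)|_U=\bigsqcup_{d'+d''=d}G_d\times^{G_{d'}\times G_{d''}}\big(\mathcal X(m',d')\times\mathcal X(m'',d'')\big)\big|_U. \tag{3}$$

Suppose Z′ and Z″ are horizontal over L′ and L″, and L′ × L″ meets U. Inducing Z′ × Z″ through (3) and taking closures gives a cycle Z′ ⊠ Z″ over L′ × L″. It is horizontal, because D − dim G_d is additive in d.

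The operation ⊠ is associative. It also commutes with restricting either factor, provided the smaller product still meets U. Both statements can be checked over a dense open set, where they follow from (3).

### The product

Let $\Delta_m\subset\mathbb C^m$ be the diagonal line. Translating t identifies the family over Δ_m with the product of Δ_m and the fibre over 0. Let $R_m=R_m^Q$ be the group of horizontal cycles over Δ_m, summed over all d, and put R₀ = ℤ. By Lemma 4, R_m has the basis

$$b_\pi=[\Delta_m\times\overline{C_\pi}],\qquad \pi\in PP_m.$$

For $Z'\in R_{m'}$ and $Z''\in R_{m''}$, define Z′Z″ to be the restriction of Z′ ⊠ Z″ from $\Delta_{m'}\times\Delta_{m''}$ to Δ_m.

**Proposition 5.** *$R^Q=\bigoplus R_m$ is a commutative, associative ring with nonnegative integer structure constants.*

*Proof.* Swapping the two blocks of coordinates of z gives commutativity. Both bracketings of a triple product equal the restriction of Z′ ⊠ Z″ ⊠ Z‴ to the diagonal line. Positivity holds because restriction preserves effective cycles. ∎

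Write b_μ (μ ∈ Ω) for the basis of R₁. Fix z with distinct coordinates. Let $Z(\mu_1,\dots,\mu_m)$ be the closure of the set of points (εz,N,x), with ε ≠ 0, whose εz_k-eigenspace has dimension vector λ − μ_k for each k. Restricting $b_{\mu_1}\boxtimes\dots\boxtimes b_{\mu_m}$ first to the line ℂz and then to 0 gives

$$b_{\mu_1}\cdots b_{\mu_m}=\text{the divisor of }\varepsilon\text{ on }Z(\mu_1,\dots,\mu_m). \tag{4}$$

Here we identify b_π with $[\overline{C_\pi}]$.

## 4. The ring is the coordinate ring

### Standard monomials

Let $p_\pi\in R_m$ be the product of the b_μ over the level weights of π.

**Proposition 6.** *We have $p_\pi=b_\pi+\sum_{\sigma\lhd\pi}a_{\pi\sigma}b_\sigma$ with $a_{\pi\sigma}\in\mathbb N$.*

*Proof.* Use (4) with $\mu_k=\lambda-d^k$ as in (1). On Z we have the closed conditions
$$\dim\ker\prod_{k\le j}(N_i-\varepsilon z_k)\ \ge\ d_i^1+\dots+d_i^j\qquad\text{for all } i,j. \tag{5}$$
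At ε = 0 they say that the Jordan type of N_i is dominated by π_i. So only terms with σ ⊴ π occur.

Let 𝒴 be the locus in the family over ℂz where equality holds throughout (5). Its fibre at ε = 0 is C_π, and for ε ≠ 0 it agrees with Z.

On 𝒴 the kernels in (5) form flags $F_i^\bullet$ with $(N_i-\varepsilon z_k)F_i^k\subset F_i^{k-1}$. The triples (ε,F,N) satisfying these inclusions form an affine bundle over the product of the ε-line and a flag variety. The pairs (ε,N) coming from 𝒴 form the open subset where the flags equal the kernels. Over this subset, $\dim\mathrm{Hom}(X_i,X_j)=\sum_kd_i^kd_j^k$ is constant, so the choices of x form a vector bundle.

Thus 𝒴 is irreducible and smooth over the ε-line. It is therefore open and dense in Z, and C_π has multiplicity one in the divisor of ε. ∎

### Degree two

Let π ∈ PP₂. Put r = d², e = d¹ − d² and η = λ − r. Thus π_i has r_i parts equal to 2 and e_i parts equal to 1. By Gabriel's theorem, the representations of Q over ℂ with dimension vector e have an open orbit. Let H lie in it, so that Ext¹(H,H) = 0. Let B list the dimension vectors of the indecomposable summands of H; these are roots. For S ⊂ B put $\beta_S=\sum_{\beta\in S}\beta$.

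**Proposition 7.** *Different members β, β′ of B satisfy ⟨β,β′⟩ = 0. The coefficient of b_π in b_μb_ν is the number of S ⊂ B with $\mu=\eta-\beta_S$ and $\nu=\eta-\beta_{B\setminus S}$.*

*Proof.* Work over the line z = (ε,−ε), and put d = d(π). Let 𝒯 ⊂ 𝒳(2,d) be the locus where each X_i has the block form $\Lambda_z^{r_i}\oplus X_i'$, with basis 1, t in each free summand. We claim that both maps
$$\mathcal X(2,d)\longleftarrow G_d\times\mathcal T\longrightarrow\mathcal X(2,e)$$
are smooth. The left map is the group action. The right map keeps only the X′_i and the maps between them.

By (2), 𝒯 is a vector bundle over 𝒳(2,e), so the right map is smooth. To lift a point along the left map, we choose for each i:

- an injective module map $\Lambda_z^{r_i}\to X_i$;
- a Λ_z-linear retraction of it;
- a basis of the kernel of that retraction.

By (2), these choices form an open subset of a vector bundle, an affine bundle and a principal bundle, respectively. This proves the claim.

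The preimage of C_π is the locus ε = 0, N′ = 0. The open part of 𝒳(2,e) where x lies in the orbit of H is a homogeneous bundle over that orbit, with fibre
$$\Sigma=\{(\varepsilon,N')\in\mathbb C\times\mathrm{End}_Q(H):N'^2=\varepsilon^2\}.$$
Smooth pullback preserves components and multiplicities. So we may compute at the origin of Σ instead of at a general point of C_π.

Since $\overline{C_\pi}$ is a component of its fibre, 0 is isolated among the square-zero elements of End_Q(H). These elements form a cone, so End_Q(H) has no nonzero nilpotents. Hence End_Q(H) = ℂ^B. There are then neither homomorphisms nor extensions between different summands of H. This gives the first assertion, as the Euler form is dim Hom − dim Ext¹.

It also shows that Σ is a union of lines indexed by the subsets S ⊂ B. On the line S, the map N′ is ε on the summands in S and −ε on the others. Each line contributes 1 to the divisor of ε. Along it, the two eigenspaces of X have dimension vectors $r+\beta_S$ and $r+\beta_{B\setminus S}$. Now apply (4). ∎

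### Identification with A

We fix signs using the Frenkel–Kac cocycle of Q. On the vector space with basis $u_\mu=u_\mu^Q$ (μ ∈ Ω), define for each root α

$$E_\alpha u_\mu=(-1)^{\langle\alpha,\lambda-\mu\rangle}u_{\mu+\alpha}, \tag{6}$$

with the right side zero if μ + α ∉ Ω. Using |(μ,α)| ≤ 1, one checks that

- $[E_\alpha,E_{-\alpha}]$ acts on u_μ by −(μ,α);
- $[E_\alpha,E_\beta]=(-1)^{\langle\alpha,\beta\rangle}E_{\alpha+\beta}$ if α + β is a root;
- all other brackets $[E_\alpha,E_\beta]$ vanish.

These are the relations of 𝔤 [K, §7.8], with $e_i=E_{\alpha_i}$ and $f_i=-E_{-\alpha_i}$. So the $u_\mu^Q$ form a weight basis of V = V(λ). We take the same highest weight vector u_λ for all Q. The bases for different Q then differ only by signs.

We use two classical facts. First, by Kostant's theorem, A = Sym(V)/(K), where K is the 𝔤-stable complement of V(2λ) in Sym²V. Second, the products of the u_μ over the level weights of π, for π ∈ PP_m, form a basis of V(mλ). For minuscule weights both facts are contained in Seshadri's standard monomial theory [Se].

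**Proposition 8.** *The assignment $u_\mu^Q\mapsto b_\mu$ extends to an isomorphism $A\cong R^Q\otimes\mathbb C$.*

*Proof.* Give V the bilinear form for which the u_μ are orthonormal, and view K inside V ⊗ V. The transpose of E_α is $-E_{-\alpha}$, so $K^\perp$ is a submodule. It contains u_λ ⊗ u_λ, and hence it contains V(2λ).

Take π ∈ PP₂ with the notation above. Both η and η − e lie in Ω, so (η,e) = ⟨e,e⟩ = |B|. This forces (η,β) = 1 for all β ∈ B. The roots in B are orthogonal, so every η − β_S lies in Ω. By Proposition 7, the coefficient of b_π in a product is obtained by pairing with
$$v_\pi=\sum_{S\subset B}u_{\eta-\beta_S}\otimes u_{\eta-\beta_{B\setminus S}}.$$
Since ⟨β,β′⟩ = 0 for different members of B, formula (6) gives
$$v_\pi=(-1)^{\langle e,r\rangle}\Big(\prod_{\beta\in B}E_{-\beta}\Big)(u_\eta\otimes u_\eta)\in V(2\lambda).$$
Up to scalars, these are Rush's vectors.

Thus K is orthogonal to every v_π, and the map Sym(V) → R ⊗ ℂ factors through A. By Proposition 6 it sends the standard monomial basis to a basis. ∎

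This defines $b^Q_\pi\in V(m\lambda)$, of weight mλ − d(π), and proves Theorem A(1).

## 5. Reflections act by toggles

**Proposition 9.** *Let i be a sink of Q, and let Q′ = s_iQ. The linear map $b^Q_\pi\mapsto b^{Q'}_{\tau_i\pi}$ is a ring isomorphism. In degree one it sends $b^Q_\mu$ to $b^{Q'}_{s_i\mu}$.*

*Proof.* Fix m and a vector d of the form d(π). Put
$$Y=\Lambda_z^{\oplus\delta_{io}}\oplus\bigoplus_{j\text{ adjacent to }i}X_j .$$
Let d′ agree with d except that $d_i'=\dim Y-d_i$. By Lemma 2, τ_i is a bijection from the plane partitions with vector d to those with vector d′.

*Step 1: a correspondence.* A point of the variety 𝒲 consists of z, the modules X_j for j ≠ i, the maps on the arrows not touching i, and an exact sequence of Λ_z-modules
$$0\to X_i'\to Y\to X_i\to0. \tag{7}$$
The outer terms have underlying spaces $\mathbb C^{d_i'}$ and $\mathbb C^{d_i}$. There are forgetful maps
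$$\mathcal X^Q(m,d)\xleftarrow{\ \varphi\ }\mathcal W\xrightarrow{\ \varphi'\ }\mathcal X^{Q'}(m,d').$$

To lift a point along φ, we choose a map Λ_z → X_i if i = o, require Y → X_i to be surjective, and choose a basis of its kernel. By (2), φ is smooth, and its nonempty fibres are irreducible of dimension $d_i'^2+\delta_{io}d_i$. Dually, the same holds for φ′, with dimension $d_i^2+\delta_{io}d_i'$. If D′ is the number D for d′, then
$$D+d_i'^2+\delta_{io}d_i=D'+d_i^2+\delta_{io}d_i'.$$
By Lemma 4, the components of this dimension in the fibre of 𝒲 over 0 are the nonempty sets $\varphi^{-1}(\overline{C_\pi})$. They are also the nonempty sets $\varphi'^{-1}(\overline{C'_\sigma})$, where C′ denotes the strata for Q′.

*Step 2: matching the components.* Write [a] = ℂ[t]/(t^a). For y ≥ x ≥ y′ there is an exact sequence
$$0\to[y+y'-x]\to[y]\oplus[y']\to[x]\to0.$$
The surjection is $(f_1,f_2)\mapsto f_1+t^{x-y'}f_2$, and its kernel is generated by $(-t^{x-y'},1)$.

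By Lemma 2, a direct sum of such sequences gives, for every π, a point of 𝒲 lying over both C_π and $C'_{\tau_i\pi}$. So none of the preimages in Step 1 is empty, and there is a bijection θ with
$$\varphi^{-1}(\overline{C_\pi})=\varphi'^{-1}(\overline{C'_{\theta\pi}}).$$
The point just constructed shows that $C'_{\tau_i\pi}$ meets $\overline{C'_{\theta\pi}}$. By semicontinuity of ranks, τ_iπ ⊴ θπ. Lemma 3 gives θ = τ_i.

*Step 3: products.* When z has distinct coordinates, (7) is the direct sum of its eigenspace sequences. If an eigenspace of X has dimension vector λ − μ, then the corresponding eigenspace of X′ has dimension vector λ − s_iμ. Smooth maps are open, so taking preimages commutes with closure. Hence
$$\varphi^{-1}Z^Q(\mu_1,\dots,\mu_m)=\varphi'^{-1}Z^{Q'}(s_i\mu_1,\dots,s_i\mu_m).$$
Take divisors of ε and use (4) and Step 2. The map $b^Q_\pi\mapsto b^{Q'}_{\tau_i\pi}$ then sends $\prod b^Q_{\mu_k}$ to $\prod b^{Q'}_{s_i\mu_k}$. These products span by Proposition 6, so the map is a ring isomorphism. ∎

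**Proof of Theorem A(2).** Let i be a sink. By Propositions 8 and 9, the map $\Phi:u^Q_\mu\mapsto u^{Q'}_{s_i\mu}$ extends to an automorphism of A sending $b^Q_\pi$ to $b^{Q'}_{\tau_i\pi}$.

The Euler forms satisfy $\langle s_ix,s_iy\rangle_{Q'}=\langle x,y\rangle_Q$. So (6) gives $\Phi E^Q_\alpha\Phi^{-1}=\pm E^{Q'}_{s_i\alpha}$ on V. Therefore $n_i^{-1}\Phi$ is a diagonal sign matrix on V that conjugates each f_j to ±f_j. Its entry at μ is a fixed sign times χ(λ−μ), for a sign character χ of the root lattice. Hence it acts by a sign on each weight space of V(mλ), which proves (2) for sinks.

The case of a source follows, because $n_i^2$ also acts by signs on weight spaces. ∎

## 6. The Coxeter element

**Proof of Theorem A(3).** Number the nodes so that $c=s_r\cdots s_1$, with arrows pointing from larger to smaller nodes. Each j is a sink of $s_{j-1}\cdots s_1Q$, and after all r reflections we return to Q. By Proposition 9, the permutation $u_\mu\mapsto u_{c\mu}$ extends to an automorphism Γ of A with

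$$\Gamma b_\pi=b_{\gamma_c\pi}. \tag{8}$$

It remains to compare Γ on V with $\dot c=n_r\cdots n_1$. From (6),
$$n_ju_\mu=(-1)^{(\mu,\alpha_j)\langle\alpha_j,\lambda-\mu\rangle}u_{s_j\mu}.$$
Fix μ. Put $a_j=(s_{j-1}\cdots s_1\mu,\alpha_j)$, so that $a=\sum a_j\alpha_j=\mu-c\mu$. By our choice of orientation, ⟨α_j,a⟩ = (μ,α_j). Hence ⟨a,x⟩ = (a−μ,x) = −(cμ,x) for all x.

The exponent of the sign in $\dot c\,u_\mu$ is therefore
$$\sum_ja_j\Big\langle\alpha_j,\ \lambda-\mu+\sum_{k<j}a_k\alpha_k\Big\rangle=\langle a,\lambda-c\mu\rangle-\sum_ja_j^2\equiv(\lambda,\lambda-c\mu)+(\rho,\mu-c\mu)\pmod2,$$
where ρ is the half-sum of the positive roots.

Let $\mathbf e(\xi)$ denote the element of the maximal torus that acts on the weight μ by $\mathbf e((\xi,\mu))$. Put
$$g=\mathbf e\big((\rho-\lambda)/2\big)\;\dot c\;\mathbf e(-\rho/2).$$
The sign formula gives $g\,u_\mu=\mathbf e(-(\lambda,\lambda)/2)\,u_{c\mu}$. So $\Gamma=\mathbf e(m(\lambda,\lambda)/2)\,g$ on V(mλ), and (8) completes the proof. ∎

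**Proof of Theorem B.** The automorphism $\Gamma^h$ fixes the generators u_μ. By (8), $\gamma_c^h=1$.

By Kostant [Ko], g is conjugate to $\mathbf e(-\rho/h)$ modulo the centre. Since 1 − c is invertible, all representatives of c are conjugate under the torus. In particular g is conjugate to all its central multiples, and so to $\mathbf e(-\rho/h)$ in G itself. Since λ is minuscule,
$$2(\lambda,\rho)=\sum_{\alpha>0}(\lambda,\alpha)^2=h(\lambda,\lambda).$$
Thus on V(mλ), Γ is conjugate to the operator acting on the weight mλ − d by $\mathbf e(\sum_i d_i/h)$. The trace of $\Gamma^k$ is therefore $F_m(\mathbf e(k/h))$. By (8), it is also the number of fixed points of $\gamma_c^k$.

For the last statement, choose Q so that the colour class + consists of sinks. Let c₊ and c₋ be the products of the simple reflections in the two classes. The alternating product ⋯c₋c₊ with h factors is w₀. Let κ be the corresponding product of toggles.

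Proposition 9 gives a ring isomorphism that sends b_μ to $b_{w_0\mu}$ and b_π to $b_{\kappa\pi}$. It therefore sends p_π to $p_{\pi^*}$. Proposition 6 gives $\kappa\pi\trianglelefteq\pi^*$, and Lemma 3 gives equality. ∎

## 7. Staircases: proof of Theorem C

We use two known results.

- Rowmotion on staircase plane partitions of height m is conjugate to promotion on m-fans of Dyck paths of length 2n. This is promotion on the highest weight words of weight zero in the 2n-th tensor power of the spin crystal of Spin(2m+1) [HKP, §§2–3; PPSS].
- For a minuscule representation M, such words index a basis of the invariants in $M^{\otimes 2n}$. Rotation of the tensor factors acts on this basis by promotion, up to a global sign [FK, W].

In particular, the order of rowmotion divides 2n. By Galois conjugation it suffices to treat d | 2n. Put k = 2n/d and $\xi=\mathbf e(1/k)$.

Write $S_a=z^a-z^{-a}$ and $C_a=z^a+z^{-a}$, and let CT denote the constant term. For a Laurent polynomial w with w(z) = w(1/z), put
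$$\mathcal D(w)=\det\big(\tfrac12\,\mathrm{CT}[\,w\,p_i\,p'_j\,]\big)_{0\le i,j<m}.$$
Here p_i and p′_i are any monic polynomials of degree i in z + 1/z; the choice does not affect the determinant. We may use $S_{i+1}/S_1$, $S_{i+1/2}/S_{1/2}$ or $C_{i+1/2}/C_{1/2}$. Replacing w(z) by w(−z) does not change 𝒟.

**Step 1: the fixed points.** Let M be the spin representation, with character $\chi_M=\prod_j C_{1/2}(z_j)$. The trace of the d-th power of rotation on the invariants is $\int\chi_M(g^k)^d\,dg$, taken over the compact group. Weyl's integration formula and Andréief's identity give

$$\#\mathrm{Fix}=|\mathcal D(-S_{1/2}^2\,\psi)|,\qquad \psi=z^{-n}(1+z^k)^d. \tag{9}$$

**Step 2: the product.** By Weyl's character formula, Cat(q) is a power of q times the symplectic character $sp_{(m^{n-1})}(q,q^2,\dots,q^{n-1})$. Put
$$\phi=\sum_a\phi_az^a=\prod_{j=1}^{n-1}(z+z^{-1}+\xi^j+\xi^{-j}).$$
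The dual Jacobi–Trudi formula [FH, §24.2] expresses this character at q = ξ as
$$\det(\phi_{i-j}-\phi_{i+j})_{1\le i,j\le m}=\mathcal D(-S_1^2\phi).$$
Let $\tilde\psi=z^{-n}(1-(-z)^k)^d$. Then $\phi=z\tilde\psi/\big((1+z)(1+(-1)^dz)\big)$, and therefore

$$|\mathrm{Cat}(\xi)|=\begin{cases}|\mathcal D(-S_{1/2}^2\,\tilde\psi)|&d\text{ even},\\ |\mathcal D(S_{1/2}C_{1/2}\,\tilde\psi)|&d\text{ odd}.\end{cases} \tag{10}$$

**Step 3: comparison.** If k is odd, then d is even and $\tilde\psi=\psi$. So (9) and (10) agree.

Let k be even. Let ℒ be the span of the $z^a$ with a ∈ ½ + ℤ and |a| < m. Let T_w be multiplication by w followed by truncation to ℒ. The C_a and the S_a span complementary subspaces of ℒ.

If w(1/z) = w(z), then T_w preserves both subspaces. Its two blocks have determinants $\mathcal D(C_{1/2}^2w)$ and $\mathcal D(-S_{1/2}^2w)$. When also w(−z) = ±w(z), the substitution z ↦ −z shows that they have equal absolute value.

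If w(1/z) = −w(z), then T_w swaps the two subspaces. Each block has determinant $\pm\mathcal D(S_{1/2}C_{1/2}w)$.

Both ψ and $\tilde\psi$ change at most by a sign under z ↦ −z. Moreover ψ is symmetric and $\tilde\psi(1/z)=(-1)^d\tilde\psi(z)$. So the squares of (9) and (10) are $|\det T_\psi|$ and $|\det T_{\tilde\psi}|$.

With $\omega=\mathbf e(1/2k)$ we have $\tilde\psi(z)=\omega^n\psi(\omega z)$. Hence $T_{\tilde\psi}$ is diagonally conjugate to $\omega^nT_\psi$. We conclude that #Fix = |Cat(ξ)|.

**Step 4: the sign.** Put
$$\beta(q)=\sum_{1\le i\le j\le n-1}q^{i+j}=\frac{q^2(1-q^{n-1})(1-q^n)}{(1-q)(1-q^2)}.$$
If $\eta^{2n}=1$ and η ≠ ±1, then β(η) is either 0 or $-2/|1-\eta|^2$. Counting the exponents divisible by k shows that the order of vanishing of Cat at ξ is
$$\frac1k\sum_{\eta^k=1}\big(\mathrm{Re}\,\eta^{2m}-1\big)\beta(\eta).$$
Every term is nonnegative. If Cat(ξ) ≠ 0, all terms vanish, so $\eta^{2m}\beta(\eta)=\beta(\eta)$ for every k-th root of unity η.

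The exponents in the numerator and denominator of Cat then agree modulo k as multisets. Pairing congruent exponents writes Cat(ξ) as a product of positive rational numbers. So Cat(ξ) ≥ 0 in all cases, and Step 3 completes the proof. ∎
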